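\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{derham}}
\theoremstyle{definition}
\newtheorem{alg}[thm]{Algorithm}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\bP{{\mathbf P}}
\def\CH{\operatorname{CH}}
\def\dlog{\operatorname{dlog}}
\def\mult{\operatorname{mult}}
\def\ord{\operatorname{ord}}
\def\del{\partial}
\numberwithin{equation}{section}

\begin{document}

\title[Undecidability in motivic and de Rham cohomology]
{Undecidability in the Motivic and de Rham Cohomology of Complex Varieties}
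\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the motivic cohomology of complex algebraic varieties cannot be computed. There is a smooth projective variety for which no algorithm decides whether a given higher Chow cycle is a boundary, with integer or with rational coefficients. The same holds for the complement of a suitable hypersurface in $\C^n$, and the group $K_2$ of a smooth affine variety can have unsolvable word problem.

We also exhibit a regular connection in four variables for which it is undecidable whether a closed $3$-form becomes exact on the complement of some hypersurface.

The proofs rest on a linear system in the $K$-theory of an elliptic curve, whose solutions are forced by the residue theorem to trace paths in a prescribed graph.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The higher Chow groups $\CH^q(X,j)$ were introduced by S.~Bloch in \cite{Bl1}. For smooth $X$ they are the motivic cohomology groups $H^{2q-j}(X,\Z(q))$ (\cite{Vo}). They map to the classical cohomology theories, and rationally they are the pieces of algebraic $K$-theory. Their elements are given by finitely many polynomial equations, so one may ask a machine whether an element is zero.

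For the classical theories there are algorithms. T.~Oaku and N.~Takayama (\cite{O-T}) computed the de Rham cohomology of the complement of a hypersurface in $\C^n$, and U.~Walther (\cite{W}) that of the complement of any closed subvariety. Localization (\cite{O-T-W}) allows coefficients in a holonomic $D$-module. \'Etale cohomology with finite coefficients is computable as well (\cite{P-T-L}, \cite{M-O}), and so is the rank of the group of cycle classes if one grants the Hodge or the Tate conjecture (\cite{Si}, \cite{P-T-L}). For motivic cohomology, as far as we know, neither an algorithm nor an obstruction has been found.

Our main result is that there is no algorithm, even for a single variety.

\begin{thmA}
Let $\Sigma\subseteq\N$ be recursively enumerable. There are a smooth projective variety $X$ over a finitely generated subfield of $\C$ and a computable sequence of classes $\xi_m$ in one motivic cohomology group of $X$, such that $\xi_m=0$ if $m\in\Sigma$, while $\xi_m$ has infinite order on $X_\C$ if $m\notin\Sigma$. One may also take for $X$ the complement of a hypersurface in affine space, or of a finite set in an abelian variety.
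\end{thmA}

The nonvanishing is proved in de Rham cohomology, and this gives a second result. The algorithms of \cite{O-T} and \cite{W} must be told which set to remove. To ask whether a form is exact on the complement of \emph{some} hypersurface is the basic question of symbolic integration in several variables. For rational forms it goes back to Picard (see \cite{C-K}, \cite{C-C-W}). With coefficients in a connection it is decidable in one variable (see \cite{A-H}).

\begin{thmB}
There is an integrable connection with regular singularities over $\Q(u_1,\ldots,u_4)$ for which no algorithm decides whether a closed $3$-form is exact.
\end{thmB}

The only fact from logic behind these theorems is that recursively enumerable sets are Diophantine (\cite{Ma}). Points of elliptic curves over function fields were used to prove undecidability by J.~Denef (\cite{De}) and by K.~Kim and F.~Roush (\cite{K-R}); see \cite{Po} for a survey. Those results concern nonlinear equations. Ours must be linear, so that solutions can be superposed, and the difficulty is to make superposition harmless. We also rely on the elliptic Steinberg relation of A.~Goncharov and A.~Levin (\cite{G-L}).

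The paper is arranged as follows. Section \ref{s-symbols} collects the tools. In section \ref{s-system} we attach a linear system to an algebraic relation $R$ on $\C^d$, and a right hand side to each pair $x,y\in\Z^d$. An integral path from $x$ to $y$ in the graph of $R$ gives a solution in $K_2$.

Section \ref{s-residues} proves the converse: any solution, even in de Rham cohomology, contains a path.

In section \ref{s-motivic} we realize the system on an open variety, and then show that up to torsion the motivic cohomology of any smooth affine variety embeds into that of a smooth projective one over a larger field.

Section \ref{s-double} reduces Hilbert's tenth problem over $\Q$ to the exactness problem in only two variables.

\section{Symbols on an elliptic curve}\label{s-symbols}

\subsection{Notation}
Fields have characteristic zero, and varieties are irreducible and quasi-projective. We write $K_j(F)$ for the Milnor $K$-groups of a field $F$. We compute $\CH^q(X,j)$ by cycles on $X\times\square^j$, where $\square={\mathbb P}^1\setminus\{1\}$ has the faces $0$ and $\infty$. Flat pull-back, proper push-forward, homotopy invariance and localization will be used freely (\cite{Bl1}, \cite{Bl2}, \cite{Le}). They commute with multiplication by $K_2$ of the ground field. One has $\CH^j(F,j)=K_j(F)$ (see \cite{To}) and $\CH^q(F,j)=0$ for $q>j$. By the usual argument with norms and specialization, a class that dies under an extension of the ground field is torsion.

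We fix an elliptic curve $E$ in Weierstrass form over $\Q$, without complex multiplication. Let $\omega=dz$ be its invariant differential and $\sigma$ its sigma function. For $a\in\C^n$ put $\omega_a=\sum a_i\,dz_i$, a form on $E^n$. For $a\in\Z^n$ let $P_a:E^n\to E$ be the map $z\mapsto a\cdot z$, so that $P_a^*\omega=\omega_a$. Degrees are taken with respect to the very ample bundle $H=\cO(3[0])^{\boxtimes n}$.

\subsection{A surface in $E^n$}
For an irreducible curve $D\subset E^n_\C$ set
\[
\ell_D=\{a\in\C^n:\omega_a|_D=0\}.
\]

\begin{lem}\label{surface}
For $n\ge3$ one can compute a smooth surface $S\subset E^n$ over $\Q$, cut out by $n-2$ sections of $H^{3n}$, such that $\dim\ell_D\le1$ for all irreducible curves $D\subset S_\C$.
\end{lem}

\begin{proof}
Consider triples consisting of sections $h=(h_1,\ldots,h_{n-2})$ of $H^{3n}$, a point $p\in E^n$, and a subspace $\Pi\subset\C^n$ of codimension two. Let $(\cO,\mathfrak m)$ be the local ring of the germ $p+\exp\Pi$. Call the triple bad if $h$ has a zero set of positive dimension on this germ. This means that $\dim_\C\cO/((h)+\mathfrak m^k)\ge k$ for all $k$. These inequalities define a decreasing sequence of Zariski closed sets ${\mathcal B}_k$ with computable equations over $\Q$. So the set $\mathcal B$ of bad triples equals ${\mathcal B}_k$ for large $k$.

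In a bad triple, some $h_i$ vanishes on a positive-dimensional component of the zero germ of $h_1,\ldots,h_{i-1}$. Since $H^{3n}$ separates any $3n+1$ points, this confines $h_i$ to finitely many subspaces of codimension greater than $3n$. Hence $\mathcal B$ has codimension greater than $3n$. The pairs $(p,\Pi)$ form a projective variety of dimension $3n-4$, so the $h$ that occur in bad triples form a proper closed subset.

By Bertini's theorem, a search therefore finds a rational $h$ and a $k$ such that $h$ defines a smooth surface and occurs in no triple of ${\mathcal B}_k$. This surface will do, because a curve with $\dim\ell_D\ge2$ lies locally in some $p+\exp\Pi$.
\end{proof}

By the Lefschetz theorem $S$ is geometrically irreducible and $\omega_a|_S\ne0$ for $a\neq0$. We regard $P_a$ as a point of $E(\Q(S))$. For $0\ne a\in\Z^n$ let $\Theta_a$ be the divisor $P_a^*[0]$ on $S$. Its components $D$ have $\ell_D=\C a$. Its class is a fixed multiple of $\omega_a\wedge\bar\omega_a$, and that of $H$ is a multiple of $\sum dz_i\wedge d\bar z_i$. Therefore
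\begin{equation}\label{degree}
\deg\Theta_a=\kappa\sum a_i^2
\end{equation}
with a constant $\kappa>0$.

\subsection{The idea of Goncharov and Levin}
For a field $K$, localization gives
\[
A_j(K):=\CH^{j+1}(E_K,j)=\operatorname{coker}\Big(K_{j+1}(K(E))\to\bigoplus_{p}K_j(K(p))\Big),
\]
where $p$ runs over the closed points of $E_K$ and the map is the tame symbol. For $P\in E(K)$ and $\alpha\in K_j(K)$ put
\[
\langle P,\alpha\rangle=([P]-[0])\cdot\alpha\in A_j(K).
\]
This is additive in both arguments. There is a homomorphism
\[
\rho:A_j(K)\to\Omega^{j+1}_{K/\Q},\qquad
\rho\langle P,\alpha\rangle=P^*\omega\wedge\dlog\alpha,
\]
which sends $\alpha\in K_j(K(p))$ to the trace of $p^*\omega\wedge\dlog\alpha$. It kills the tame symbol of $\alpha'\in K_{j+1}(K(E))$ by the residue theorem, applied to the image of $\omega\wedge\dlog\alpha'$ in $\Omega^1_{K(E)/K}\otimes_K\Omega^{j+1}_{K/\Q}$.

The elliptic analog of the Steinberg relation ought to say that $\langle z,\sigma(z)\rangle$ is zero, but $\sigma$ is not a function on $E$. A way around this was found in \cite{G-L}. We prove the version that we need, following their argument.

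Let $c$ run over the standard basis vectors of $\Z^n$ and the sums of two distinct ones. There are unique integral quadratic forms $Q_c$ with $a\otimes a=\sum_cQ_c(a)\,c\otimes c$. For $0\neq a\in\Z^n$ put
\[
\Psi_a(z)=\sigma(a\cdot z)\prod_c\sigma(c\cdot z)^{-Q_c(a)}.
\]
These are the net polynomials of K.~Stange (\cite{St}). The factor of automorphy of $\sigma(a\cdot z)$ depends homomorphically on $a\otimes a$, so $\Psi_a$ is a rational function on $E^n$. It is determined by its divisor and its leading term at the origin. Hence it is defined over $\Q$ and can be computed from $a$. We restrict it to $S$.

\begin{lem}\label{steinberg}
Let $\nu:\Z^n\to\Z$ have finite support, contained in the half-space where the first coordinate is positive. Suppose that $\sum\nu_a\,g(a)=0$ for every polynomial $g$ of degree at most $3$. Then $\sum\nu_a\langle P_a,\Psi_a\rangle=0$ in $A_1(\Q(S))$.
\end{lem}

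\begin{proof}
The Laurent polynomial $\sum\nu_aY^a$ vanishes to order four at $(1,\ldots,1)$. So it is an integral combination of products $Y^b\prod_{k=1}^4(Y_{i_k}-1)$ with $b$ in the half-space, and we may assume that it is one such product. Write
\[
Y^b(Y_{i_1}-1)(Y_{i_2}-1)=\sum\nu'_uY^u,\qquad
(Y_{i_3}-1)(Y_{i_4}-1)=\sum\nu''_vY^v.
\]
Both $\nu'$ and $\nu''$ annihilate polynomials of degree at most one, and $u+v\ne0$ on their supports. Thus $\sum\nu'_u[P_u]$ and $\sum\nu''_v[P_{-v}]$ are the disjoint divisors of two functions $\phi,\psi$ on $E_{\Q(S)}$. The tame symbol of $\{\phi,\psi\}$ and Weil reciprocity give
\[
\sum\nu'_u\langle P_u,\psi(P_u)\rangle+\sum\nu''_v\langle P_v,\phi(P_{-v})\rangle=0.
\]
It therefore suffices to prove, in $\Z^n\otimes\Q(S)^*$, that
\begin{equation}\label{tensor}
\sum\nu'_u\,u\otimes\psi(P_u)+\sum\nu''_v\,v\otimes\phi(P_{-v})=\sum\nu_a\,a\otimes\Psi_a.
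\end{equation}
As $\Z^n$ is free, we may enlarge $\Q(S)$ to the field of meromorphic functions on a small ball in $S(\C)$, lifted to $\C^n$. There
\[
\phi(w)=\prod\sigma(w-u\cdot z)^{\nu'_u},\qquad
\psi(w)=\prod\sigma(w+v\cdot z)^{\nu''_v}
\]
up to factors independent of $w$. These factors drop out of (\ref{tensor}) because $\sum\nu'_uu=\sum\nu''_vv=0$. Since $\sigma$ is odd and $\sum\nu'_u=0$, the left side of (\ref{tensor}) is
\[
\sum\nu'_u\nu''_v\,(u+v)\otimes\sigma((u+v)\cdot z)=\sum\nu_a\,a\otimes\sigma(a\cdot z).
\]
This is the right side, because $\sum\nu_aQ_c(a)\,a=0$ for all $c$.
\end{proof}

\subsection{De Rham cohomology of function fields}
For a complex variety $Z$ let $\cH^i(Z)$ be the space of closed rational $i$-forms modulo exact ones. It is the direct limit of the groups $H^i_{dR}(U,\C)$ over the nonempty open sets $U\subseteq Z$. A prime divisor $G$ on a smooth model of $Z$ gives a residue map $\del_G:\cH^i(Z)\to\cH^{i-1}(G)$. We use the following standard facts, also for classes with values in a vector space.

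\begin{itemize}
\item[(R1)] If the closed form $\theta$ is regular at the generic point of $G$, then $\del_G(\dlog u\wedge\theta)=\ord_G(u)\,\theta|_G$ and $\del_G(\theta\wedge\eta)=\pm\theta|_G\wedge\del_G\eta$.
\item[(R2)] Let $Z$ be smooth and projective. For $\eta\in\cH^1(Z)$ the divisor $\sum_G\del_G(\eta)\,G$ is homologous to zero. A nonzero holomorphic $1$-form is nonzero in $\cH^1(Z)$.
\item[(R3)] Let $X$ be smooth and $\eta\in\cH^2(X)$. For each prime divisor $Z\subset X$ choose a resolution $\tilde Z$, and let $c_Z$ be the push-forward to $X$ of the divisor $\sum_G\del_G\del_Z(\eta)\,G$ on $\tilde Z$. Then $\sum_Zc_Z=0$ as a cycle (\cite{B-O}).
\end{itemize}

\section{Constructing a certain linear system}\label{s-system}

In this section we turn paths in a graph into solutions of a linear system. The vertices of the graph will be represented by cubes that polynomials of low degree cannot tell apart.

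\subsection{Cubes}\label{ss-cubes}
Fix $d\ge1$ and $e\ge2$, put $n=d+e+4$, and take $S$ from lemma \ref{surface}. Denote the coordinates on $\C^n$ by $(a_0,t_1,\ldots,t_{e+3},x_1,\ldots,x_d)$.

\begin{df}
For $x\in\C^d$, the \emph{cube} $C_x$ consists of the vectors
\[
a=(1,t_1,\ldots,t_{e+2},t_1+t_2,x),\qquad t_1,\ldots,t_{e+2}\in\{0,1\}.
\]
The sign of $a$ is $\epsilon_a=(-1)^{t_1+\cdots+t_{e+2}}$.
\end{df}

A signed sum over $C_x$ is a finite difference of order $e+2$. So for a polynomial $g$,
\begin{equation}\label{moments}
\sum_{a\in C_x}\epsilon_a\,g(a)\quad
\begin{cases}
\text{is zero}&\text{if }\deg g<e+2,\\
\text{is independent of }x&\text{if }\deg g=e+2.
\end{cases}
\end{equation}

Let $T=(\Z^n)^{\otimes e}$. We abbreviate $a^{\otimes e}$ to $a^e$, and likewise for subspaces. A form $g$ of degree $e$ is viewed as the linear function on symmetric tensors with $g(a^e)=g(a)$. We shall need the two forms
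\[
\lambda=t_3t_4\cdots t_{e+2},\qquad\lambda_0=t_3^{e-1}(a_0-t_3).
\]
The second vanishes on all cubes, and
\begin{equation}\label{finite}
\lambda(a)\ne0,\ \lambda_0(a)=0\quad\Longrightarrow\quad a_0\ne0.
\end{equation}

For a field $K\supseteq\Q(S)$ define $B_1:K_j(K)\otimes T\to A_j(K)\otimes(\Z^n)^{\otimes(e-1)}$ by
\[
B_1(\alpha\otimes a\otimes v)=\langle P_a,\alpha\rangle\otimes v,\qquad a\in\Z^n,\ v\in(\Z^n)^{\otimes(e-1)}.
\]
For $x\in\Z^d$ put
\[
f_x=\sum_{a\in C_x}\epsilon_a\,\Psi_a\otimes a^e\in\Q(S)^*\otimes T.
\]

\begin{lem}\label{beta}
The element $\beta=B_1f_x$ does not depend on $x$.
\end{lem}

\begin{proof}
The coordinates of $B_1f_x$ are the sums $\sum_{a\in C_x}\epsilon_a\,g(a)\langle P_a,\Psi_a\rangle$, with $g$ a monomial of degree $e-1$. By (\ref{moments}), lemma \ref{steinberg} applies to the difference of these sums for two values of $x$.
\end{proof}

The divisor of $f_x$, which has coefficients in $T$, is $\Delta_x-\Delta_\infty$, where
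\begin{gather*}
\Delta_x=\sum_{a\in C_x}\epsilon_a\,\Theta_a\otimes a^e,\qquad
\Delta_\infty=\sum_c\Theta_c\otimes h_c,\\
h_c=\sum_{a\in C_x}\epsilon_a\,Q_c(a)\,a^e.
\end{gather*}
By (\ref{moments}), the tensor $h_c$ may be computed from the cube over any point of $\C^d$. Notice also that $\mult_D\Delta_x\in\ell_D^e$ for every curve $D$. Finally, (\ref{degree}) gives
\begin{equation}\label{delta}
\delta:=\lambda(\deg\Delta_x)=(-1)^e\,2\kappa\ne0.
\end{equation}
Indeed the signed sum picks out the coefficient of $t_1\cdots t_{e+2}$, to which only $(t_1+t_2)^2\lambda$ contributes.

\subsection{The system attached to a relation}\label{ss-system}
Let $R\subseteq\C^d\times\C^d$ be an algebraic set that contains the diagonal and is defined by polynomials of degree at most $e$. Write $\sim$ for the equivalence relation on $\C^d$ generated by $R$. Let $W\subseteq T\otimes T$ be the subgroup generated by the tensors
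\[
a^e\otimes b^e,\qquad a\in C_x,\quad b\in C_y,\quad(x,y)\in R\cap(\Z^d\times\Z^d).
\]
It is free of finite rank.

From now until the end of section \ref{s-residues}, $K=\Q(S\times S)$. Points, forms and functions pulled back from the second factor are written $P'_b$, $\omega'_b$, $f'_y$. Let $r=2n^{2e-1}$, and define $\bP:T\otimes T\to E(K)^r$ by
\[
\bP\big((a\otimes v)\otimes(b\otimes w)\big)=\big(P_a\otimes v\otimes b\otimes w,\ P'_b\otimes a\otimes v\otimes w\big)
\]
for $a,b\in\Z^n$. Our system is the map
\[
B:K_2(K)\otimes T\otimes T\to A_2(K)^r,\qquad B(\alpha\otimes v)=\langle\bP(v),\alpha\rangle,
\]
with the unknown restricted to $K_2(K)\otimes W$. Here the bracket is taken componentwise. The right hand sides are
\[
\xi(x,y)=B(f_x\cdot f'_y),\qquad x,y\in\Z^d,
\]
where the dot denotes the product $K^*\otimes K^*\to K_2(K)$.

\begin{prop}\label{path}
If $x$ and $y$ are joined by a chain of integral points in which neighbors are related by $R$, in one order or the other, then $\xi(x,y)\in B(K_2(K)\otimes W)$.
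\end{prop}

\begin{proof}
By lemma \ref{beta}, the first half of the coordinates of $\xi(x,y)$ is $\beta\cdot f'_y$, which depends only on $y$. In the same way the second half depends only on $x$. So the class of $\xi(x,y)$ modulo $B(K_2(K)\otimes W)$ has the form $\pi(x)-\pi'(y)$.

For an integral pair $(x,y)\in R$ this class is zero, since $f_x\cdot f'_y$ comes from $K_2(K)\otimes W$. Taking $x=y$ shows that $\pi=\pi'$. It follows that $\pi$ is constant along the chain.
\end{proof}

\section{Residues of a solution}\label{s-residues}

We now prove a converse of proposition \ref{path}. Denote again by $B$ the operator $\eta\otimes v\mapsto\bP(v)^*\omega\wedge\eta$ on differential forms. It induces
\[
B:\cH^2(S\times S)\otimes T\otimes T\to\cH^3(S\times S)^r,
\]
and $\rho\circ B=B\circ\dlog$. Geometric arguments in this section take place over $\C$.

\subsection{The homogeneous equation}
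Let $\eta\in\cH^2(S\times S)\otimes T\otimes T$ be symmetric in each of the two groups of $e$ tensor slots, and assume that $B\eta=0$. For a prime divisor $Z\subset S\times S$ and a prime divisor $G$ on its resolution $\tilde Z$, put $v_G=\del_G\del_Z\eta\in(T\otimes T)_\C$.

Apply $\del_G\del_Z$ to the equation $B\eta=0$. By (R1) and (R2) we obtain
\begin{equation}\label{contract}
\omega_a|_G=0,\qquad\omega'_b|_G=0
\end{equation}
whenever $a$ arises from $v_G$ by contracting all slots but the first, and $b$ by contracting all but the $(e+1)$st.

\begin{lem}\label{product}
If $v_G\ne0$, then $G$ dominates neither factor of $S\times S$. If moreover its image is a surface, then this surface is a product $D\times D'$ of curves, $\ell_D$ and $\ell_{D'}$ are lines, and $v_G\in\ell_D^e\otimes\ell_{D'}^e$.
\end{lem}

\begin{proof}
In (\ref{contract}) we can choose $a$ and $b$ nonzero. Since $\omega_a$ and $\omega_b$ do not vanish on $S$, the first claim follows. So an image of dimension two is a product $D\times D'$. Now (\ref{contract}) says that all the contractions $a$ lie in $\ell_D$ and all the $b$ in $\ell_{D'}$. Symmetry and lemma \ref{surface} give the rest.
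\end{proof}

Thus each cycle $c_Z$ of (R3) has the form $c=\sum v(D,D')\,[D\times D']$ with $v(D,D')\in\ell_D^e\otimes\ell_{D'}^e$. To such a cycle we attach a \emph{matrix}, with rows and columns indexed by the lines in $\C^n$:
\[
|c|(\ell,\ell')=\sum_{\ell_D=\ell,\ \ell_{D'}=\ell'}\deg D\,\deg D'\;v(D,D')\ \in\ \ell^e\otimes\ell'^{\,e}.
\]
It has finitely many nonzero entries. Their sum is the intersection number of $c$ with the product of the two hyperplane classes. By (R2),
\begin{equation}\label{total}
\text{the entries of }|c_Z|\text{ add up to zero.}
\end{equation}

We have no control over which divisors $Z$ occur in $\eta$. The next lemma shows that none of them can serve as a shortcut in the graph.

\begin{lem}\label{column}
If $Z$ dominates the first factor, then $|c_Z|$ is concentrated in one column.
\end{lem}

\begin{proof}
Assume that $c_Z\ne0$. Let $C$ be a general hyperplane section of the first factor and $Y$ its preimage in $\tilde Z$. By Bertini's theorem $Y$ is a smooth irreducible surface. As $C$ is general, the finitely many $G$ with $v_G\ne0$ cut out on $Y$ divisors without common components. Put $\Gamma=\sum v_G\,G|_Y$.

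Some $G$ with $v_G\neq0$ maps onto a product $D\times D'$, and $C$ meets $D$. Hence $\Gamma\ne0$. By lemma \ref{product}, $\Gamma$ is supported in fibers of $Y\to C$, and by (R2) it is numerically trivial. Zariski's lemma (\cite{BHPV}, III.8.2) says that the kernel of the intersection form on the components of a connected fiber is spanned by the whole fiber. So $\Gamma$ is a combination of whole fibers of the Stein factorization of $Y\to C$.

Let $Y_0$ be a fiber whose coefficient $w$ is not zero, and let $b\ne0$ be a contraction of $w$ in all slots but the $(e+1)$st. Each component of $Y_0$ lies in some $G$ for which $v_G$ is a nonzero multiple of $w$. By (\ref{contract}), $\omega'_b$ vanishes on all these components. So the closed semipositive form $\sqrt{-1}\,\omega'_b\wedge\overline{\omega'_b}$ has integral zero over $Y_0$, and hence over every fiber. It follows that $\omega'_b$ vanishes on every curve in a fiber of $Y\to C$.

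Now let $D\times D'$ be any product of curves in $Z$, and take $p\in C\cap D$. Some curve in the fiber of $Y$ over $p$ maps onto $\{p\}\times D'$. Therefore $\ell_{D'}=\C b$.
\end{proof}

\begin{lem}\label{margins}
All row sums and all column sums of the matrix $\mu=\sum_D|c_{D\times S}|$ are zero.
\end{lem}

\begin{proof}
Each $|c_{D\times S}|$ is concentrated in one row, so its row sums vanish by (\ref{total}). On the other hand (R3) gives $\mu=-\sum|c_Z|$, with $Z$ running over the divisors that dominate the first factor. The column sums of these matrices vanish by lemma \ref{column} and (\ref{total}).
\end{proof}

\subsection{Recovering the path}

\begin{prop}\label{converse}
Let $x,y\in\Z^d$. If the class of $\rho\,\xi(x,y)$ lies in $B(\cH^2(S\times S)\otimes W)$, then $x\sim y$.
\end{prop}

\begin{proof}
Let this class be $B\zeta$, where $\zeta$ has values in $W_\C$. Then
\[
\eta=\dlog(f_x\cdot f'_y)-\zeta
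\]
solves the homogeneous equation. Let $\mu$ be its matrix from lemma \ref{margins}. We compare $\mu$ with $\mu_0=|\Delta_x\times\Delta_y|$.

Modulo $W_\C$, the coefficient of $D\times D'$ in $c_{D\times S}$ is
\[
\mult_D(\Delta_x-\Delta_\infty)\otimes\mult_{D'}(\Delta_y-\Delta_\infty).
\]
The tensors $h_c$ can be computed from $C_x$ as well as from $C_y$, and $R$ contains $(x,x)$ and $(y,y)$. Hence all terms that involve $\Delta_\infty$ lie in $W$, and $\mu\equiv\mu_0$ modulo $W_\C$. Call a pair of lines $(\ell,\ell')$ \emph{allowed} if $\ell^e\otimes\ell'^{\,e}\subseteq W_\C$. Since the entries of both matrices at $(\ell,\ell')$ lie on the line $\ell^e\otimes\ell'^{\,e}$, they agree unless the pair is allowed.

Set $\chi(\ell)=1$ if $\ell$ is spanned by a vector $(1,t,x')$ with $x'\sim x$, and $\chi(\ell)=0$ otherwise. Consider the linear function
\[
I(\mu)=\sum_{\ell,\ell'}\big(\chi(\ell)-\chi(\ell')\big)\,(\lambda\otimes\lambda)\big(\mu(\ell,\ell')\big).
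\]
By lemma \ref{margins}, $I(\mu)=0$.

We claim that allowed pairs contribute nothing to $I$, for either matrix. Let $(\C a,\C b)$ be allowed, with $\lambda(a)\lambda(b)\ne0$. A form of bidegree $(e,e)$ that vanishes on the generators of $W$ vanishes at $(a,b)$. Applied to $\lambda_0\otimes\lambda$ and $\lambda\otimes\lambda_0$, together with (\ref{finite}), this lets us normalize $a=(1,t,x')$ and $b=(1,t',y')$. Applied to the homogenized equations of $R$, it gives $(x',y')\in R$. So $\chi(\C a)=\chi(\C b)$, as claimed.

Consequently $I(\mu_0)=I(\mu)=0$. But if $x\not\sim y$, then $\chi$ is $1$ on the lines through $C_x$ and $0$ on those through $C_y$. In that case $I(\mu_0)=\delta^2\ne0$ by (\ref{delta}).
\end{proof}

\subsection{Undecidability}\label{ss-undec}
Let $\Sigma\subseteq\N$ be recursively enumerable. By the theorem of Davis, Putnam, Robinson and Matiyasevich (\cite{Ma}) there is an integral polynomial $\Phi$ such that $m\in\Sigma$ if and only if $\Phi(m,w)=0$ for some $w\in\Z^k$. Put $d=k+2$ and write the points of $\C^d$ as $(m,w,i)$. Let $R$ be the union of the diagonal, the graphs of the $k$ translations $w_j\mapsto w_j+1$, and the set
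\[
\{((m,w,0),(m,w,1)):\Phi(m,w)=0\}.
\]
Related points differ by an integral vector and have the same $m$. So $(m,0,0)\sim(m,0,1)$ exactly when $m\in\Sigma$, and then the chain is integral. Choose $e$ large enough for $R$, and set
\[
\xi(m)=\xi\big((m,0,0),(m,0,1)\big).
\]

On $M=K\otimes(W\oplus\Z^r)$ define a connection by
\begin{equation}\label{connection}
\nabla(\zeta,\theta)=(d\zeta,\ d\theta+B\zeta).
\end{equation}
The entries of $B$ are closed holomorphic forms on $S\times S$, so $\nabla$ is integrable and regular. A closed form $(0,\varphi)$ is exact if and only if $\varphi$ is cohomologous to $B\zeta$ for a closed $W$-valued form $\zeta$. The closed $3$-forms $\varphi_m=(0,\rho\,\xi(m))$ can be computed from $m$.

\begin{prop}\label{equiv}
The following are equivalent.
\begin{enumerate}
\item $m\in\Sigma$.
\item $\xi(m)\in B(K_2(K)\otimes W)$.
\item A nonzero multiple of $\xi(m)$ lies in $B(K_2(K)\otimes W)$.
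\item $\varphi_m$ is exact over $K$.
\item $\varphi_m$ is exact over $\C(S\times S)$.
\end{enumerate}
\end{prop}

\begin{proof}
Proposition \ref{path} gives (1)$\Rightarrow$(2), the map $\rho$ gives (3)$\Rightarrow$(4), and proposition \ref{converse} gives (5)$\Rightarrow$(1). The remaining two steps are trivial.
\end{proof}

Write $K$ as a finite extension of $\Q(u_1,\ldots,u_4)$. Then $M$ is a regular connection over that field, with the same de Rham complex. Taking $\Sigma$ nonrecursive, we obtain

\begin{thm}\label{derham}
There is an integrable connection with regular singularities over $\Q(u_1,\ldots,u_4)$ for which no algorithm decides whether a closed $3$-form is exact. It makes no difference whether primitives are sought over $\Q(u_1,\ldots,u_4)$ or over $\C(u_1,\ldots,u_4)$.\qed
\end{thm}

\section{Motivic cohomology}\label{s-motivic}

It remains to find the cokernel of our system inside the cohomology of a variety. We do this first for an open variety and then pass to a projective one.

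\subsection{The complement of a finite set}
Let $K$ be a field and $\Lambda\subseteq E(K)^r$ a subgroup with a given finite set of generators. Let $U$ be the complement in $E^r_K$ of the points $kP$, where $P$ is a generator and $0\le k\le r$. With $\iota_i:E\to E^r$ the $i$th axis, define
\[
\iota:A_j(K)^r\to\CH^{r+j}(U,j),\qquad\iota(\xi)=r!\sum_i(\iota_{i*}\xi_i)|_U.
\]
Write $\langle\Lambda,K_j(K)\rangle$ for the subgroup of $A_j(K)^r$ generated by the $\langle P,\alpha\rangle$ with $P\in\Lambda$.

\begin{lem}\label{open}
Let $\xi$ be a sum of elements $\langle P,\alpha\rangle$ with $P\in E(K)^r$. If $\xi\in\langle\Lambda,K_j(K)\rangle$, then $\iota(\xi)=0$. If $\iota(\xi)$ is torsion, then a nonzero multiple of $\xi$ lies in $\langle\Lambda,K_j(K)\rangle$.
\end{lem}

\begin{proof}
Let $P=(P^1,\ldots,P^r)$ be a generator. In $\CH_0(E^r)$ the class $[kP]$ is the exterior product of the classes $[0]+k([P^i]-[0])$. It is thus a polynomial in $k$ of degree at most $r$, with linear coefficient $\sum_i\iota_{i*}([P^i]-[0])$. By Newton's interpolation formula, $r!$ times this coefficient is an integral combination of $[0],[P],\ldots,[rP]$. So it vanishes on $U$, which proves the first claim.

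If $\iota(\xi)$ is torsion, localization gives an equation
\[
N\sum_i\iota_{i*}\xi_i=\sum_{p\notin U}[p]\cdot\alpha_p
\]
on $E^r$, with $N\ne0$ and $\alpha_p\in K_j(K)$. Push it forward along the $i$th projection to $E$, and subtract its push-forward along the zero map. The result is $N\xi_i=\sum_p\langle p^i,\alpha_p\rangle$. As all $p$ lie in $\Lambda$, the second claim follows.
\end{proof}

\subsection{From affine to projective varieties}
A class on an open variety need not extend to a compactification. We make it extend by multiplying it with a symbol that has an entry equal to $1$ at each point of the boundary. Conditions of this kind are familiar from the study of toric symbols (\cite{D-K}). Our task is to arrange that no information is lost.

\begin{prop}\label{projective}
Let $V$ be a smooth affine variety over $F$. For some $N$ there are a smooth projective variety $X$ over $F(s_1,\ldots,s_N)$ and homomorphisms
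\[
\CH^q(V,j)\to\CH^{q+N}(X,j+N)\qquad(q,j\ge0)
\]
which commute with multiplication by $K_2(F)$ and have torsion kernels.
\end{prop}

\begin{proof}
Embed $V$ in $\A^k$ and pull it back along the finite flat map ${\mathbb G}_m^k\to\A^k$ with components $u_i+u_i^{-1}+c_i$. For general $c\in F^k$ the preimage is smooth. Let $V_0$ be one of its components. It is finite and flat over $V$, so pull-back to $V_0$ has torsion kernel. Put $N=2k$ and $u_{k+i}=u_i^{-1}$. Then $u_1,\ldots,u_N$ are units on $V_0$, and they define a closed embedding into $\A^N$.

The function $\psi(\tau)=\tau/(1-\tau)^2$ is regular on $\square$ and vanishes exactly on the two faces. Starting from $V_0$, let $V_i$ be the generic fiber of
\begin{equation}\label{fibration}
V_{i-1}\times(\A^1\setminus\{1\})\to\A^1,\qquad(v,\tau_i)\mapsto s_i=\psi(\tau_i)/u_i(v).
\end{equation}
It is a smooth affine variety over $F(s_1,\ldots,s_i)$, on which $\tau_i$ is a unit.

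The map $\xi\mapsto\{\tau_i\}\cdot\xi$ from $\CH^q(V_{i-1},j)$ to $\CH^{q+1}(V_i,j+1)$ is injective. Indeed, if $\{\tau_i\}\cdot\xi$ vanishes on $V_i$, then it vanishes on the complement of finitely many fibers of (\ref{fibration}). The fiber over $0$ is $V_{i-1}\times\{0\}$, and the boundary map of the localization sequence for this fiber sends $\{\tau_i\}\cdot\xi$ to $\pm\xi$. By induction, $\xi\mapsto\{\tau_1,\ldots,\tau_N\}\cdot\xi$ embeds the groups of $V_0$ into those of $V_N$.

Over $F(s_1,\ldots,s_N)$ we have
\[
V_N=\{(v,\tau)\in V_0\times\square^N:\psi(\tau_i)=s_iu_i(v)\text{ for all }i\}.
\]
So $\tau:V_N\to\square^N$ is a base change of the closed embedding $(s_iu_i):V_0\to\A^N$. Its image meets no face, because the $s_iu_i$ are units.

Let $X$ be a smooth projective compactification of $V_N$. Since $\tau$ is proper, its graph is closed in $X\times\square^N$. Push-forward along this graph takes cycles on $V_N\times\square^j$ to cycles on $X\times\square^{N+j}$ that miss the faces in the first $N$ coordinates. It therefore preserves proper intersection with the faces, takes degenerate cycles to degenerate ones, and commutes with the boundary up to the sign $(-1)^N$. We get a map
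\[
\CH^q(V_N,j)\to\CH^{q+N}(X,j+N),
\]
which commutes with multiplication by constant symbols. Followed by restriction to $V_N$, it is multiplication by $\{\tau_1,\ldots,\tau_N\}$. Its composite with the pull-back from $V$ thus has torsion kernel.
\end{proof}

We can now give the precise form of the main theorem.

\begin{thm}\label{main}
Let $\Sigma\subseteq\N$ be recursively enumerable. There are a finitely generated field $F\subset\C$, a smooth geometrically irreducible variety $X$ over $F$, finitely many classes $\gamma_v\in\CH^q(X,j)$, and an algorithm that produces from $m\in\N$ sums of symbols $\alpha_{v,m}\in K_2(F)$, with the following property. The class
\[
\xi_m=\sum_v\gamma_v\cdot\alpha_{v,m}\in\CH^{q+2}(X,j+2)
\]
is zero if $m\in\Sigma$, and has infinite order on $X_\C$ if $m\notin\Sigma$. One can choose $X$ to be any one of the following:
\begin{itemize}
\item[(a)] the complement of a finite set in an abelian variety, with $j=0$;
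\item[(b)] affine, with $j=0$;
\item[(c)] the complement of a hypersurface in affine space, with $j=1$;
\item[(d)] projective.
\end{itemize}
\end{thm}

\begin{proof}
(a) Keep the notation of subsection \ref{ss-undec}. Let $F=K$, embedded in $\C$ in any way, and let $U$ be the variety attached to $\Lambda=\bP(W)$. Let $v$ run over a basis of $T\otimes T$. Expanding $f_x\cdot f'_y$ in this basis gives
\[
\xi(m)=\sum_v\langle\bP(v),\alpha_{v,m}\rangle
\]
with computable $\alpha_{v,m}$. Put $\gamma_v=\iota\langle\bP(v),1\rangle\in\CH^r(U,0)$, where $1\in K_0(K)$. Then $\xi_m=\iota(\xi(m))$. By proposition \ref{equiv} and lemma \ref{open}, this class is zero for $m\in\Sigma$ and has infinite order otherwise. Infinite order survives the extension to $\C$.

(b) By \cite{Jo} there is an affine variety $V$ which is a torsor under a vector bundle over $U$. It has the same higher Chow groups as $U$.

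(c) Embed $V$ in $\A^k$ with codimension $c\ge1$. The boundary map
\[
\CH^{r+i+c}(\A^k\setminus V,i+1)\to\CH^{r+i}(V,i)
\]
is an isomorphism for $i=0$ and $i=2$, since the neighboring groups of $\A^k$ vanish. So the theorem holds for $\A^k\setminus V$. Let $g_1,\ldots,g_l$ define $V$. The complement of the hypersurface $\sum y_ig_i=0$ in $\A^{k+l}$ is the product of ${\mathbb G}_m$ with $\{\sum y_ig_i=1\}$, and the latter is an affine bundle over $\A^k\setminus V$. Pull-back to this complement is therefore injective.

(d) Apply proposition \ref{projective} to $V$. To make $X$ geometrically irreducible, regard it as a variety over the field $H^0(X,\cO_X)$, and embed that field in $\C$.
\end{proof}

\begin{cor}
There is a smooth affine complex variety $V$ such that $K_2(V)$ has unsolvable word problem, and a smooth projective complex variety $X$ such that $K_j(X)\otimes\Q$ has unsolvable word problem for some $j$. In both cases vanishing is undecidable for linear combinations of finitely many fixed classes, with coefficients in $K_2$ of a finitely generated field.
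\end{cor}

\begin{proof}
For smooth $X$, the Chern character is a multiplicative isomorphism from $K_*(X)\otimes\Q$ to $\bigoplus_q\CH^q(X,*)\otimes\Q$ (\cite{Bl1}, \cite{Le}). This gives both statements rationally. For the integral statement, replace the points in the zero-cycles $\gamma_v$ by their structure sheaves. The first half of the proof of lemma \ref{open} holds word for word in $K_0(E^r)$, so the resulting class in $K_2(U)=K_2(V)$ is zero for $m\in\Sigma$.
\end{proof}

\begin{rem}
Over a finitely generated field the boundaries can be enumerated. So the word problem there is never harder than the halting problem, and theorem \ref{main} shows that this bound is attained. Our method says nothing about the classical Chow groups $\CH^q(X,0)$, about varieties over number fields, or about Picard's problem for the trivial connection.
\end{rem}

\section{Double integrals}\label{s-double}

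With one copy of $S$ in place of two, the residues of a solution no longer describe a path. They still detect a rational point, and this suffices for a result in two variables if the connection is part of the input.

Let $\Phi\in\Z[x_1,\ldots,x_d]$ be nonconstant and put $e=\max(2,\deg\Phi)$. We use the notation of subsection \ref{ss-cubes}, now with $K=\Q(S)$. Let $W\subseteq T$ be the group of symmetric tensors on which the forms $\lambda_0$ and $a_0^e\Phi(x/a_0)$ vanish. As before, $B_1$ also denotes the corresponding operator on differential forms.

\begin{prop}\label{rational}
The following are equivalent.
\begin{enumerate}
\item $\Phi$ has a zero in $\Q^d$.
\item A nonzero multiple of $\beta$ lies in $B_1(K^*\otimes W)$.
\item The class of $\rho\beta$ lies in $B_1(\cH^1(S)\otimes W)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x$ be a rational zero with denominator $N$. Then
\[
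f=\sum_{a\in C_x}\epsilon_a\,\Psi_{Na}\otimes(Na)^e
\]
lies in $K^*\otimes W$. By (\ref{moments}), lemma \ref{steinberg} applies to each coordinate of $B_1f-N^{e+2}B_1f_0$. So $B_1f=N^{e+2}\beta$, and (1) implies (2). Applying $\rho$ shows that (2) implies (3).

Assume that $\rho\beta=B_1\zeta$ with $\zeta\in\cH^1(S)\otimes W$, and put $\eta=\dlog f_0-\zeta$. Then $B_1\eta=0$, which gives $\del_D\eta\in\ell_D^e$ as in lemma \ref{product}. Consider
\[
w_D=\mult_D\Delta_0-\del_D\eta=\mult_D\Delta_\infty+\del_D\zeta.
\]
The first expression lies in $\ell_D^e$. The second lies in $W_\C$, because the $h_c$ can be computed from the cube over a complex zero of $\Phi$. By (R2) and (\ref{delta}),
\[
\sum_D\deg D\cdot\lambda(w_D)=\delta\ne0.
\]
Hence there is a curve $D$ with $\ell_D=\C a$, $a^e\in W_\C$ and $\lambda(a)\ne0$. By (\ref{finite}) we may take $a=(1,t,x)$, and then $\Phi(x)=0$.

Finally, $\ell_D$ consists of the invariant forms that vanish on the abelian subvariety generated by $D-D$. Since $E$ has no complex multiplication, such a subspace of $\C^n$ is defined over $\Q$. So $x$ is rational.
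\end{proof}

This proves the correctness of the following reduction.

\begin{alg}
Input: a nonconstant polynomial $\Phi$ with integer coefficients.

Output: a finite-dimensional vector space $M$ over $\Q(u_1,u_2)$ with a regular integrable connection, and an element $g\in M$, such that $g\in\del_{u_1}M+\del_{u_2}M$ if and only if $\Phi$ has a rational zero.

Begin
\begin{enumerate}
\item Find $S$ by lemma \ref{surface}, and write $K=\Q(S)$ as a finite extension of $\Q(u_1,u_2)$.
\item Compute a basis of $W$ and the $2$-form $\rho\beta=B_1\dlog f_0$.
\item With $r=n^{e-1}$, give $M=K\otimes(W\oplus\Z^r)$ the connection (\ref{connection}) for $B_1$.
\item Return $M$ and the element $g$ with $g\,du_1\wedge du_2=(0,\rho\beta)$.
\end{enumerate}

End.
\end{alg}

By lemma \ref{open} with $j=1$, condition (2) also says that $\iota(\beta)$ is torsion. We conclude

\begin{thm}
Hilbert's tenth problem over $\Q$ reduces to the exactness problem for $2$-forms with values in a regular connection over $\Q(u_1,u_2)$. It also reduces to deciding whether a class in a group $\CH^q(U,1)$ is torsion, for smooth varieties $U$ over fields of transcendence degree two.\qed
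\end{thm}

According to the recent preprint \cite{OA}, no algorithm decides whether an integral polynomial has a rational zero. Granting that result, both problems are undecidable. Nothing else in this paper depends on it.

\end{document}
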